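\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathcal{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Cay}{Cay}

\title[Nucleation with Frame-Indifference]{On Scaling Laws for Cubic-to-Tetragonal Nucleation with Full Frame-Indifference}
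\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the scaling exponent of the nucleation barrier for the cubic-to-tetragonal phase transformation in three-dimensional, geometrically nonlinear elasticity. The energy is $SO(3)$ invariant and the transformation strain need not be small. If the transformation preserves volume, the minimal energy of a nucleus of large volume $V$ is $V^{2/3+o(1)}$. Hence the law $V^{9/11}$ of the geometrically linear theory does not persist. If the transformation changes volume and satisfies a compatibility condition, the minimal energy is $V^{4/5+o(1)}$. Both upper bounds rest on a regularity result: the three-well problem has exactly stress-free solutions with affine boundary data and with gradient in $W^{s,p}$ whenever $sp<1$. This range is optimal.
\end{abstract}
\maketitle

\section{Introduction}

In this article we study the energy which is needed to create a martensitic nucleus of prescribed volume in austenite. R\"uland and Tribuzio \cite{RT23} analysed this problem for multi-well energies from which frame-indifference has been removed. In their examples the exponent of the barrier grows with the order of lamination of the parent phase. For a second order laminate in three dimensions they find the lower bound $V^{9/11}$, which is also the law proved by Kn\"upfer, Kohn and Otto \cite{KKO13} for the geometrically linearized cubic-to-tetragonal transformation. Both models are substitutes for the frame-indifferent one. We determine the exponent for the frame-indifferent model itself and find that it is different.

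\subsection{The model and the general setting}

Let $\lambda_1\neq\lambda_2$ be positive numbers. Following \cite{BJ87}, we describe austenite by the well $SO(3)$ and martensite by
\[
K=\bigcup_{j=1}^3SO(3)U_j,\qquad U_j=\lambda_2I+(\lambda_1-\lambda_2)e_j\otimes e_j,\qquad \Delta:=\det U_j=\lambda_1\lambda_2^2 .
\]
For a deformation $u\in\id+H^1(\R^3;\R^3)$, a phase indicator $\chi\in BV_{loc}(\R^3;\{I,U_1,U_2,U_3\})$ and $\epsilon>0$ we set
\[
E_\epsilon(u,\chi):=\int_{\R^3}\dist^2(\nabla u,SO(3)\chi)\,dx+\epsilon|D\chi|(\R^3).
\]
The nucleus is the set $M=\{\chi\ne I\}$, and the quantity of interest is
\[
E_\epsilon(V):=\inf\{E_\epsilon(u,\chi):\ |M|=V\}.
\]

\subsection{The main results}

\subsubsection{Volume-preserving transformations}
The condition $\Delta=1$ is the nonlinear counterpart of the trace-free strains in \cite{KKO13}. In this case the barrier is almost that of the classical isoperimetric problem.

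\begin{thm}\label{thm:1}
Let $\Delta=1$ and $\sigma>0$. There exist constants $C_1=C_1(K)>0$ and $C_2=C_2(K,\sigma)$ such that for all $V,\epsilon>0$
\[
C_1\,\epsilon V^{\frac23}\le E_\epsilon(V)\le C_2\,\epsilon V^{\frac23}\Big(1+\frac V{\epsilon^3}\Big)^{\sigma}.
\]
Moreover, $E_\epsilon(V)/(\epsilon V^{2/3})\to\infty$ as $V/\epsilon^3\to\infty$.
\end{thm}

Thus the exponent is $2/3$, and the upper bound is false for $\sigma=0$. We do not determine the subalgebraic correction. Nor do we track the dependence of $C_2$ on the strain, so the theorem does not say up to which volume the linear theory is a good approximation.

\subsubsection{Transformations with a change of volume}
If $\Delta\neq1$, the nucleus strains its surroundings. We obtain the exponent which Kn\"upfer and Kohn \cite{KK11} found in the linear theory for a single variant that is compatible with austenite.

\begin{thm}\label{thm:2}
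Let $\Delta\neq1$, let $\sigma>0$ and assume that
\begin{equation}\label{eq:habit}
\lambda_2<1<\lambda_1\lambda_2\qquad\text{or}\qquad\lambda_1\lambda_2<1<\lambda_2 .
\end{equation}
There exist constants $C_1=C_1(K)>0$ and $C_2=C_2(K,\sigma)$ such that for all $V,\epsilon>0$
\[
C_1r_\epsilon(V)\le E_\epsilon(V)\le C_2r_\epsilon(V)\Big(1+\frac V{\epsilon^3}\Big)^{\sigma},
\quad\text{where}\quad
r_\epsilon(V)=\begin{cases}\epsilon V^{\frac23}&V\le\epsilon^3,\\ \epsilon^{\frac35}V^{\frac45}&V>\epsilon^3.\end{cases}
\]
The lower bound does not require \eqref{eq:habit}.
\end{thm}

Under \eqref{eq:habit} no single variant is compatible with austenite. For fixed $\lambda_2\neq1$ the condition holds whenever $\Delta$ is close to one.

\subsubsection{Exactly stress-free microstructures}
For $0<\vartheta<1$ we consider the wells with reduced strain and their lamination convex hulls,
\[
K_\vartheta:=\bigcup_{j=1}^3SO(3)\Delta^{\frac{1-\vartheta}3}U_j^\vartheta,\qquad \mathcal U:=\bigcup_{0<\vartheta<1}K_\vartheta^{lc}.
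\]
The set $\mathcal U$ contains $\Delta^{1/3}I$, and more generally every diagonal matrix of determinant $\Delta$ with entries strictly between $\lambda_1$ and $\lambda_2$ (see Lemma \ref{lem:diag}).

\begin{thm}\label{thm:3}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, $F\in\mathcal U$, $0<s<1$ and $1\le p<\infty$. The problem
\begin{equation}\label{eq:incl}
\nabla u\in K\ \text{ a.e. in }\Omega,\qquad u=Fx\ \text{ on }\p\Omega,
\end{equation}
has a Lipschitz solution with $\nabla u\in W^{s,p}(\Omega)$ if and only if $sp<1$.
\end{thm}

The proof also shows that the singularly perturbed Dirichlet problem with datum $F$ has energy at most $\epsilon^{1-o(1)}$ (see Proposition \ref{prop:exact}). In the linear theory, data of second lamination order have energy of order $\epsilon^{1/2}$ \cite{RT24}.

\subsection{Relation to the literature}

Nucleation barriers in the geometrically linear theory were derived in \cite{KK11,KKO13,BG15,KO19}, and without gauge invariance in \cite{RT23,TZ24}. Laminates of higher order in the linear theory are treated in \cite{MR25}. The closest geometrically nonlinear result is \cite{AKKR22}. It concerns one variant in two dimensions and bi-Lipschitz deformations. Our lower bound in Theorem \ref{thm:2} uses the covering argument of \cite{KK11}, as does \cite{AKKR22}, but the local estimate is proved differently.

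For the three-well problem, Kirchheim \cite{K98} showed that solutions with $\nabla u\in BV$ are rigid. Dolzmann and Kirchheim \cite{DK03} showed that $\Delta^{1/3}I$ is a relative interior point of the quasiconvex hull, and Conti, Dolzmann and Kirchheim \cite{CDK07} constructed Lipschitz solutions of \eqref{eq:incl} for an open set of data. The idea of approaching $K$ through wells with reduced strain goes back to \cite{CDK07}. Convex integration solutions with $sp$ below some positive threshold were obtained for other wells in \cite{RZZ18,DPR20}, and their connection with scaling laws was pointed out in \cite{RTZ19}. From these works we take the observation that a lamination close to a well causes an error proportional to the distance to that well. We are not aware of an earlier regularity result for the solutions of \cite{CDK07}.

\subsection{Outline of the article}

The main work takes place close to the wells. The distance of a deformation gradient to $K$ can be reduced by a large factor $m$ by inserting thin twin plates, and the standard construction needs about $m$ plates per unit length. We gather these plates into very thin bundles. Almost all of the material then remains in large blocks, on which the procedure can be repeated. The four twin systems of a well have to be bundled simultaneously, since the room needed to end the plates of one system is provided by the strain which is left in the others. This room is absent in the linear theory. It is also degenerate, because the four systems span only four of the five deviatoric strain directions, and the fifth is available only at second order. All constructions therefore have to obey an additional differential constraint.

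Section \ref{sec:prelim} collects auxiliary results, two of which are proved in the appendix. Section \ref{sec:patterns} reduces the constructions near the wells to a linear problem for a scalar potential, and Section \ref{sec:cost} solves this problem. Theorems \ref{thm:3}, \ref{thm:1} and \ref{thm:2} are proved in Sections \ref{sec:exact}, \ref{sec:pres} and \ref{sec:change}, respectively.

\section{Preliminary results}\label{sec:prelim}

We fix exponents $0<2\beta<\gamma<\gamma'<1$. In the end $\gamma-2\beta$ will be close to one. Constants, including those in $\lesssim$ and $\sim$, may always depend on $K$ and on these exponents. We write $Q=(0,1)^3$ and $d=\dist(\cdot,\p Q)$. We use the rigidity estimate of \cite{FJM02}: on every ball $B$,
\begin{equation}\label{eq:FJM}
\min_{R\in SO(3)}\int_B|\nabla u-RU|^2\lesssim\int_B\dist^2(\nabla u,SO(3)U),\qquad U\in\{I,U_1,U_2,U_3\}.
\end{equation}

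\subsection{Normalization and small volumes}\label{sec:normal}

Rescaling lengths gives $E_\epsilon(V)=\epsilon^3E_1(V/\epsilon^3)$, so it suffices to consider $\epsilon=1$. The isoperimetric inequality yields $E_1(V)\gtrsim V^{2/3}$ for all $V$. Taking $u=\id$ and a ball of one variant yields $E_1(V)\lesssim V+V^{2/3}$. This proves the bounds of Theorems \ref{thm:1} and \ref{thm:2} for bounded $V$.

\subsection{Tilings and families of planes}\label{sec:tilings}

A \emph{tiling} of a bounded open set $\Omega$ is a countable family $\W$ of disjoint, open, axis-parallel cubes in $\Omega$ which covers $\Omega$ up to a null set. With $\ell(W)$ denoting the side length, its \emph{content} is
\[
[\W]:=\sum_{W\in\W}\ell(W)^{3-\gamma}.
\]
If $0<r\le\dist(\cdot,\p\Omega)$ is Lipschitz, Whitney's construction gives a tiling with $\overline W\subset\Omega$ and $\ell(W)\sim r$ on $W$. We call it the Whitney tiling for $r$, the default being $r=\dist(\cdot,\p\Omega)$. Its content is comparable to $\int_\Omega r^{-\gamma}$. For the default choice the content is finite if $\Omega$ is Lipschitz, and at most $C(\operatorname{diam}\Omega)^{3-\gamma}$ if $\Omega$ is convex. It is also finite for $\Omega=Q\setminus\Gamma$ if, in each Whitney cube of $Q$, the closed set $\Gamma$ lies in boundedly many uniformly Lipschitz graphs. The Whitney cubes of $Q$ itself are taken from the grids $7^{-l}\Z^3$.

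To refine laminates towards $\p Q$, in the spirit of \cite{KM94}, we use the following planes. Let $h\le1$ be a power of $7$. Take a smooth partition of unity associated with the Whitney cubes of $Q$, and merge all functions which belong to cubes of side at least $h$ into one. This gives a partition of unity $(\zeta_\iota)$ and powers $h_\iota$ of $7$ with $h_\iota\sim\min\{h,d\}$ on $\supp\zeta_\iota$ and $|\nabla^m\zeta_\iota|\le C_mh_\iota^{-m}$. Colour the indices with boundedly many colours, so that two supports of the same colour have distance $\gtrsim\max\{h_\iota,h_{\iota'}\}$. Assign to the colours numbers which, together with $1$, are rationally independent, and let $o_\iota$ be the number assigned to $\iota$. For $1\le|n|\le2$ and $0<\mu<1$ put
\begin{equation}\label{eq:comb}
s_\iota(x):=\frac{x\cdot n}{\mu h_\iota}-o_\iota .
\end{equation}
Only finitely many ratios $h_\iota/h_{\iota'}$ occur for nearby supports. Hence each of the sets $\supp\zeta_\iota\cap\{s_\iota=m\}$, $m\in\Z$, has distance at least $c\mu h_\iota$ from all the others, with an absolute constant $c$. Finally, let $b\in C^{1,1}(\R)$ be a $1$-periodic function with $b'''=\sum_{m\in\Z}\delta_m-1$.

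\subsection{The Cayley transform}\label{sec:cayley}

Let $\Cay(X):=(I+\frac12X)(I-\frac12X)^{-1}=I+X+\frac12X^2+O(|X|^3)$. Then $\Cay(N)=I+N$ if $N^2=0$, and
\begin{equation}\label{eq:detcay}
\det\Cay(X)-1=\frac{\tr X+\frac14\det X}{\det(I-\frac12X)}.
\end{equation}
Suppose that $v:\R^3\to\R^3$ satisfies $v(x)-v(y)=(N+E)(x-y)$ for all $x,y$, where $N$ and $E$ may depend on $x,y$, and where $N^2=0$, $|N|\le C$ and $|E|$ is small in terms of $C$. Then $\id\pm\frac12v$ are bi-Lipschitz homeomorphisms of $\R^3$, and
\[
\Psi_v:=(\id+\tfrac12v)\circ(\id-\tfrac12v)^{-1}\qquad\text{satisfies}\qquad\nabla\Psi_v\big(y-\tfrac12v(y)\big)=\Cay(\nabla v(y)).
\]
If $v=By$ outside $Q$, then $\Psi_v=\Cay(B)x$ outside $(I-\frac12B)Q$.

\subsection{Volume-preserving corrections}

The additional constraint mentioned in the introduction is encoded by
\[
\mathcal L:=\{X\in\R^{3\times3}:\ \tr X=0,\ X_{23}+X_{32}=0\}.
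\]
We set
\[
k:=\frac{\lambda_2^2-\lambda_1^2}{\lambda_2^2+\lambda_1^2}\in(-1,1)\setminus\{0\},\qquad
\D\psi:=k\big((\p_2^2-\p_3^2)\psi,\,-\p_1\p_2\psi,\,\p_1\p_3\psi\big).
\]
Then $\nabla\D\psi\in\mathcal L$ for every scalar function $\psi$.

The first of the next two lemmas is a weighted version of a result of Dacorogna and Moser \cite{DM90}. The second is a quantitative version of the piecewise affine approximation in \cite{MS99} which respects $\mathcal L$ to first order. Both are proved in Appendix \ref{app}.

\begin{lem}\label{lem:moser}
Let $\int_Qf=0$ and $|f|+d|\nabla f|\le a$ with $a$ small. Then there is a bi-Lipschitz map $\Phi:Q\to Q$ with $\Phi=\id$ on $\p Q$, $\det\nabla\Phi=1+f$ and $|\nabla\Phi-I|\lesssim a$.
\end{lem}

\begin{lem}\label{lem:flat}
Let $\Psi=\id+\D\psi+w$ on a cube $W$, with $\det\nabla\Psi=1$, $|\nabla^3\psi|\le a$, $|\nabla w|\le a'$ and $a+a'$ small. Then there are a Lipschitz map $\tilde\Psi$ with $\tilde\Psi=\Psi$ on $\p W$ and $\det\nabla\tilde\Psi=1$, and a tiling of $W$ of content $\lesssim\ell(W)^{3-\gamma}$, such that on each of its cubes $\tilde\Psi$ is affine with
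\[
\nabla\tilde\Psi=I+X+Y,\qquad X\in\mathcal L,\quad|X|\lesssim a,\quad|Y|\lesssim a^2+a'.
\]
\end{lem}

\section{Close to the wells: Reduction to a linear problem}\label{sec:patterns}

In Sections \ref{sec:patterns}--\ref{sec:exact} austenite plays no role. Multiplying all deformations by a constant, we assume there that $\lambda_2=1$. We write $\Sigma=\{F:\det F=\Delta\}$ and
\[
\kappa:=k(\lambda_1^2-1)=-\frac{2k^2}{1+k}.
\]

\subsection{States and their cost}

A matrix $F$ has the \emph{state} $P=(\theta_2,z_2,\theta_3,z_3,\tau)\in\R^5$ \emph{at level} $\eta>0$ if, after a permutation of the coordinates, its metric $\sC=F^TF$ satisfies
\begin{equation}\label{eq:state}
\sC_{jj}=1-2k\eta\theta_j,\quad\sC_{1j}=\kappa\eta z_j\quad(j=2,3),\qquad\sC_{23}=\eta^2(k\kappa z_2z_3-2k^2\tau).
\end{equation}
If $F\in\Sigma$, $P$ is bounded and $\eta$ is small, then $\dist(F,K)\lesssim\eta$. One may think of $\eta\theta_j$ as the volume fraction of variant $j$ in a matrix of variant $1$. Having the state $t\circ P:=(t\theta_2,tz_2,t\theta_3,tz_3,t^2\tau)$ at level $\eta$ is the same as having the state $P$ at level $t\eta$. Let
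\[
\Pi:=\{P:\ |z_2|<\theta_2,\ |z_3|<\theta_3,\ |\tau|<\theta_2\theta_3\},
\]
and fix a closed ball $\mathcal K\subset\Pi$ centred at $P_*=(1,0,1,0,0)$.

\begin{defi}\label{def:cost}
The \emph{cost} $\Lambda(P)\in[0,\infty]$ is the infimum of all $A$ for which there are $c,\eta_0>0$ and a neighbourhood of $P$ with the following property. If $F\in\Sigma$ has a state in this neighbourhood at a level $\eta\le\eta_0$, then there are a Lipschitz map $u$ with $u=Fx$ on $\p Q$ and a tiling $\W$ of $Q$ such that on each $W\in\W$ the map $u$ is affine, its gradient lies in $\Sigma$ and has a state in $\mathcal K$ at a level $\eta_W\in[c\eta,\eta]$, and
\[
\sum_{W\in\W}\Big(\frac{\eta_W}\eta\Big)^\beta\ell(W)^{3-\gamma}\le A .
\]
\end{defi}

The following properties are immediate from the definition.
\begin{enumerate}
\item[(C1)] $\Lambda$ is upper semicontinuous. Hence $\mathcal F:=\{\Lambda<\infty\}$ is open and $\Lambda$ is bounded on its compact subsets. If $\mathcal C$ is compact and $A>\sup_{\mathcal C}\Lambda$, then one choice of $c,\eta_0$ works on a neighbourhood of $\mathcal C$.
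\item[(C2)] $\Lambda(P_*)\le1$, and $\Lambda(t\circ P)\le t^\beta\Lambda(P)$ for $0<t\le1$.
\item[(C3)] $\Lambda$ is invariant under the exchange of $(\theta_2,z_2)$ and $(\theta_3,z_3)$.
\end{enumerate}
Our goal is to show that $\Lambda=0$ on $\Pi$.

\subsection{Linearization in the matrix and in a twin plate}

For a symmetric $3$-tensor $T=\nabla^3\psi$ we write $X=X(T)=\nabla\D\psi\in\mathcal L$. The metric of $U_1\Cay(\eta X)$ is $U_1^2+\eta(U_1^2X+X^TU_1^2)+O(\eta^2)$. As $X_{32}=-X_{23}$, its $(2,3)$ entry equals
\[
\eta^2\Big(\tfrac12X_{13}(\lambda_1^2X_{12}+X_{21})+\tfrac12X_{12}(\lambda_1^2X_{13}+X_{31})+X_{23}(X_{22}-X_{33})\Big)+O(\eta^3).
\]
Thus $U_1\Cay(\eta X)$ has the state $\pi(T)+O(\eta)$ at level $\eta$, where $\pi(T)$ is given by
\begin{equation}\label{eq:pi}
\begin{gathered}
\theta_j=-\frac{X_{jj}}k,\qquad z_j=\frac{\lambda_1^2X_{1j}+X_{j1}}\kappa,\\
\tau=\frac{(X_{13}-kz_3)z_2+(X_{12}-kz_2)z_3}{2(1+k)}+\frac{X_{23}(\theta_2-\theta_3)}{2k}.
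\end{gathered}
\end{equation}

The four twin systems of the first well are indexed by $j\in\{2,3\}$ and a sign:
\[
n_j^\pm=e_1\pm e_j,\qquad T_j^\pm=\tfrac16(-1)^j\nabla^3(x\cdot n_j^\pm)^3,\qquad N_j^\pm=X(T_j^\pm)=k\,n_j^\mp\otimes n_j^\pm .
\]
We have $(N_j^\pm)^2=0$ and $U_1(I+N_j^\pm)\in SO(3)U_j$. We also need $T_*=\nabla^3(-2x_1x_2x_3)$, for which $X(T_*)=2k(e_2\otimes e_3-e_3\otimes e_2)$. By \eqref{eq:pi},
\begin{equation}\label{eq:piq}
\pi\Big(\sum_{j,\pm}q_j^\pm T_j^\pm+\xi T_*\Big)\quad\text{has}\quad\theta_j=q_j^++q_j^-,\quad z_j=q_j^+-q_j^-,\quad\tau=\xi(\theta_2-\theta_3).
\end{equation}

Next we linearize inside a plate of variant $2$. Fix a sign $\varsigma$ and let $n=n_2^\varsigma$, $a=n_2^{-\varsigma}$, $N=N_2^\varsigma$ and $t=x\cdot n-t_0$. For a smooth function $\varphi$, write the metric of $U_1\Cay(N+\eta\nabla\D\varphi)$ as $U_2^2+\eta\dot\sC+O(\eta^2)$. In view of \eqref{eq:state} with the indices $1$ and $2$ exchanged, the state stays bounded only if $\dot\sC_{13}=0$. The next lemma achieves this by a small displacement $\phi$ of the plate. Let
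\[
\Theta:=\frac{2+k}4\p_1^2+\frac{2-k}4(\p_2^2-\p_3^2).
\]

\begin{lem}\label{lem:plate}
There is a linear map $\pi'$ from symmetric $3$-tensors to $\R^5$ of the form
\[
\pi'(T)=(\ast,\ast,\theta_3(T),\xi(T),0),\qquad\xi(T_2^\pm)=\xi(T_3^\pm)=0,\quad\xi(T_*)=1,
\]
with the following property. For every $S\in\R^2\times\{0\}^3$ there is a linear function $l(x_1,x_2)$ such that, for every smooth $\psi_0$ and with
\[
\phi=\Theta\psi_0+l+\mathrm{const},\qquad\varphi=\psi_0-\tfrac12\phi t^2,
\]
we have on the plane $\{t=0\}$
\[
\dot\sC_{13}=0,\qquad\Big(-\frac{\dot\sC_{11}}{2k},\frac{\dot\sC_{12}}\kappa,-\frac{\dot\sC_{33}}{2k},\frac{\dot\sC_{23}}\kappa,0\Big)=\pi'(\nabla^3\psi_0)+S .
\]
\end{lem}

\begin{proof}
Let $A=I+\frac12N$ and $Y=\nabla\D\varphi$. Then $\Cay(N+\eta Y)=A(I+\eta Y)A+O(\eta^2)$, so
\begin{equation}\label{eq:Cdot}
\dot\sC=A^T(\sC_0Y+Y^T\sC_0)A,\qquad\sC_0:=A^TU_1^2A .
\end{equation}
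The matrix $\sC_0$ has the eigenvectors $a,n,e_3$ with the eigenvalues $(1+k)^{-1}$, $1-k$ and $1$. We have $Ae_1=e_1+\frac k2a$ and $\sC_0Ae_1=e_1-\frac k2n$. Since $(\D\varphi)_3=k\p_1\p_3\varphi$, it follows that
\[
\dot\sC_{13}=\p_3\Big((e_1-\tfrac k2n)\cdot\D\varphi+k(e_1+\tfrac k2a)\cdot\nabla\p_1\varphi\Big)=2k\,\p_3\Theta\varphi .
\]
On the plane $\{t=0\}$, which is parallel to $e_3$, we have $\Theta\varphi=\Theta\psi_0-\phi=-l-\mathrm{const}$. Hence $\dot\sC_{13}=0$ there.

On this plane $Y$ is a linear function of $\nabla^3\psi_0$ and $\nabla l$. The part which depends on $\nabla^3\psi_0$ defines $\pi'$. Moreover $\D(\frac12\phi t^2)=k\phi a$ on the plane, so $Ye=Xe-k(\p_e\phi)a$ for tangential $e$, where $X=\nabla\D\psi_0$. This gives $\dot\sC_{33}=2X_{33}$ and
\[
-\varsigma\dot\sC_{23}=a\cdot\dot\sC e_3=\frac{a\cdot Xe_3-2k\,\p_3\Theta\psi_0}{1+k}+e_3\cdot Xa .
\]
The triple $(a\cdot Xe_3,\ \p_3\Theta\psi_0,\ e_3\cdot Xa)$ equals $0$ for $T_2^\pm$, $\pm(k,-\frac k2,-k)$ for $T_3^\pm$, and $\varsigma(-2k,0,2k)$ for $T_*$. The right hand side is therefore $0$, $0$ and $-\varsigma\kappa$, as claimed.

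It remains to show that every $S$ is attained. Let $\psi_0=0$. Then $\dot\sC e_3=0$ and $\tr(U_2^{-2}\dot\sC)=0$, so $(\dot\sC_{11},\dot\sC_{12})$ determines $\dot\sC$. Suppose that $\dot\sC=0$. From $a\cdot\dot\sC a=-4k(1+k)^{-1}\p_al$ we get $\nabla l=sn$ for some $s\in\R$. Then $Y=-3sN$ and $a\cdot\dot\sC n=-12k(1+k)^{-1}s$, so $s=0$. Thus $l\mapsto(\dot\sC_{11},\dot\sC_{12})$ is injective, and hence onto $\R^2$.
\end{proof}

The symmetry $\psi\mapsto-\psi(x_1,x_3,x_2)$ gives the corresponding statement for plates of variant $3$. There the third component of $\pi'$ is $\theta_2(T)$, and the fourth component again vanishes on all $T_j^\pm$.

\subsection{From twin patterns to deformations}

\begin{defi}
A \emph{twin pattern} for a state $P$ is a function on $Q$ of the form
\[
\psi=\psi_0+\frac12\sum_\alpha(-1)^{j_\alpha}G_\alpha\,(t_\alpha)_+^2
\]
with the following properties, the constants being independent of $\alpha$.
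\begin{enumerate}
\item[(i)] $t_\alpha$ is affine and $\nabla t_\alpha$ is one of the normals $n_{j_\alpha}^\pm$.
\item[(ii)] $G_\alpha\ge0$ is smooth and its support has distance $d_\alpha>0$ from $\p Q$. This support has diameter at most $Cd_\alpha$ and distance at least $cd_\alpha$ from the other supports. Moreover $|\nabla^mG_\alpha|\le C_md_\alpha^{1-m}$ for $m\ge0$.
\item[(iii)] $\psi_0$ is smooth and $|\nabla^m(\psi_0-\psi_*)|\le C_md^{3-m}$ for $m\ge0$. Here $\psi_*$ is a homogeneous cubic, and with $T_0=\nabla^3\psi_*$ the first four components of $\pi(T_0)$ and $P$ agree.
\end{enumerate}
We write $\Gamma=\bigcup_\alpha\supp G_\alpha\cap\{t_\alpha=0\}$, $T=\nabla^3\psi$ on $Q\setminus\Gamma$, and $\pi_P(T)=\pi(T)+P-\pi(T_0)$. By $\pi_\alpha'$ we denote the map of Lemma \ref{lem:plate} for the twin system of $\alpha$.
\end{defi}

The field $\D\psi$ is a linearized displacement which slips along $\Gamma$. The next proposition turns the slip surfaces into twin plates. They are so thin that they do not contribute to the cost.

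\begin{prop}\label{prop:real}
There is a constant $C_0=C_0(K,\gamma)$ with the following property. Let $\psi$ be a twin pattern for $P$. Assume that there are a compact set $\mathcal C\subset\mathcal F$ and $S\in\R^2\times\{0\}^3$ with
\begin{equation}\label{eq:hyp}
\pi_P(T(x))\in\mathcal C,\qquad\pi_\alpha'(T(x))+S\in\mathcal C\qquad\text{for all }x\in Q\setminus\Gamma\text{ and all }\alpha .
\end{equation}
Then $P\in\mathcal F$. Moreover, if $\W$ is a tiling of $Q$ of finite content whose closed cubes lie in $Q\setminus\Gamma$, then
\begin{equation}\label{eq:real}
\Lambda(P)\le C_0\sum_{W\in\W}\ell(W)^{3-\gamma}\sup_{\mathcal N_W}\Lambda .
\end{equation}
Here, with $x_W$ the centre of $W$ and $\omega_W=\ell(W)\sup_W|\nabla T|$, the set $\mathcal N_W$ consists of the states which differ from $\pi_P(T(x_W))$ by at most $C_0\omega_W$ in the first four components and by at most $C_0\omega_W(\omega_W+\sup_W|T|)$ in the last one.
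\end{prop}

\begin{proof}
In this proof $C$ and $O(\cdot)$ may depend on the pattern, on $\mathcal C$ and on $S$, while $C_0$ may not. In Steps 2 and 3, estimates near a point are written in units of length in which $d\sim1$ at that point.

\emph{Step 1: The boundary datum.} Let $F\in\Sigma$ have a state $P'$ close to $P$ at a small level $\eta$. By symmetry we may assume that no permutation is needed in \eqref{eq:state}. By \eqref{eq:piq}, adding a cubic of size $O(|P'-P|)$ turns $\psi$ into a pattern for $P'$. This moves the states in \eqref{eq:hyp} and the sets $\mathcal N_W$ by $O(|P'-P|)$, which is harmless by (C1). All estimates below are uniform in $P'$, so we write $P$ for $P'$.

The metrics of $F$ and of $U_1\Cay(\eta X(T_0))$ differ by $O(\eta^2)$. For the $(1,1)$ entry this follows from the determinant. Hence
\[
F=RU_1\Cay(B),\qquad B=\eta X(T_0)+\eta^2Z,\qquad R\in SO(3),\quad Z=O(1).
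\]
By \eqref{eq:detcay}, $\tr Z=O(\eta)$. To leading order the term $\eta^2Z$ only shifts $\tau$ by a constant, and comparison with $F$ identifies this constant. Thus, for bounded $T$,
\begin{equation}\label{eq:matrixstate}
RU_1\Cay(\eta X(T)+\eta^2Z)+O(\eta^3)\quad\text{has the state}\quad\pi_P(T)+O(\eta).
\end{equation}

\emph{Step 2: Inserting the plates.} Let $\phi_\alpha$ be as in Lemma \ref{lem:plate}, with the constant chosen such that $\phi_\alpha$ vanishes at a point of $\supp G_\alpha$. Put $H_\alpha=t_\alpha-\eta\phi_\alpha$ and
\[
\psi_\eta=\eta\psi_0+\frac16\sum_\alpha(-1)^{j_\alpha}\big((H_\alpha)_+^3-(H_\alpha-\eta G_\alpha)_+^3\big).
\]
Each summand is of class $C^{2,1}$ and vanishes outside $\supp G_\alpha$. The \emph{interfaces} are the sets $\{H_\alpha=0\}$ and $\{H_\alpha=\eta G_\alpha\}$ in $\supp G_\alpha$. The \emph{plates} are the sets $\{0<H_\alpha<\eta G_\alpha\}$, and the rest of $Q$ is the \emph{matrix}. We consider one plate, drop the index $\alpha$, and assume by symmetry that $j_\alpha=2$. Up to errors $O(\eta^2)$ in every $C^m$ norm, $\psi_\eta$ equals
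\[
\eta\psi_0\ \text{ if }H<0,\qquad\tfrac16t^3+\eta(\psi_0-\tfrac12\phi t^2)\ \text{ in the plate},\qquad\eta(\psi_0+\tfrac12Gt^2)\ \text{ if }H>\eta G .
\]
In the matrix, $T_\eta:=\eta^{-1}\nabla^3\psi_\eta$ is therefore within $O(\eta)$ of a value of $T$, and $\nabla T_\eta=O(1)$.

Let $\sC$ be the metric of $U_1\Cay(\nabla\D(\eta\psi_0+\frac16H^3)+\eta^2Z)$. This is a smooth function near $\supp G$. In the plate, the last component of the state vanishes if $\sC_{13}=\frac k\kappa\sC_{12}\sC_{23}$. By Lemma \ref{lem:plate}, and since $t=H+\eta\phi$,
\[
\sC_{13}-\tfrac k\kappa\sC_{12}\sC_{23}=\eta Hg_1+\eta^2g_2
\]
with functions $g_1,g_2$ which are bounded in $C^2$. We remove this error by setting
\[
w=-\big(\tfrac12\eta g_1\bar H^2+\eta^2g_2\bar H\big)e_3,\qquad\bar H=\min\{H_+,\eta G\},\qquad v=\D\psi_\eta+\eta^2Zy+\sum_\alpha w_\alpha .
\]
In the matrix $w=O(\eta^3)$ in $C^2$. In the plate $H=O(\eta)$ and $\p_3H=O(\eta)$, so
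\[
\nabla w=-(\eta Hg_1+\eta^2g_2)\,e_3\otimes n+O(\eta^3),\qquad\nabla^2w=O(\eta),\qquad\nabla\dv w=O(\eta^2).
\]
For $Y=e_3\otimes n$, formula \eqref{eq:Cdot} gives $\dot\sC_{13}=1$. Hence in the plate the last component of the state of $U_1\Cay(\nabla v)$ is $O(\eta)$. Since $\nabla^3\psi_0=T$ on the side $t<0$, Lemma \ref{lem:plate} and \eqref{eq:hyp} show that the whole state is within $O(\eta)$ of $\mathcal C$. We also record that $\nabla v=N+O(\eta)$ and $\nabla^2v=O(\eta)$ in the plate.

\emph{Step 3: Correcting the determinant.} We extend $v$ by $By$ outside $Q$. We have $|v-By|\le C\eta d$, and a segment which is short compared to its distance to $\p Q$ meets at most one of the supports. So Section \ref{sec:cayley} applies, and $\Psi_v$ has the boundary values $\Cay(B)x$ on $Q_\eta=(I-\frac12B)Q$. We transport matrix, plates and interfaces by $\id-\frac12v$. Since $N^Tn=0$, the two interfaces of a plate remain graphs of height and slope $O(\eta)$ over $\{t=0\}$.

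Let $J=\det\nabla\Psi_v$. By \eqref{eq:detcay} and $\cof N=0$, the quantity $|J-1|+|\nabla J|$ is $O(\eta^3)$ in the matrix and $O(\eta^2)$ in the plates. We first remove the jumps of $J$. Choose cut-off functions $\zeta_\alpha$ with disjoint supports which equal one within distance $cd_\alpha$ of $\supp G_\alpha$. With $\nu_\alpha=\nabla t_\alpha/\sqrt2$ put
\[
h_\alpha(x)=\int_{-\infty}^0\big(\zeta_\alpha(J-1)\big)(x+s\nu_\alpha)\,ds,\qquad\Phi_1=\id+\sum_\alpha\zeta_\alpha h_\alpha\nu_\alpha .
\]
The function $h_\alpha$ and its derivatives orthogonal to $\nu_\alpha$ are $O(\eta^3)$. Indeed, the plate has thickness $O(\eta)$, and the jumps of $J$, which are $O(\eta^2)$, are multiplied by slopes $O(\eta)$. Therefore
\[
\nabla\Phi_1=I+\zeta^2(J-1)\nu\otimes\nu+O(\eta^3),\qquad\det\nabla\Phi_1=1+\zeta^2(J-1)+h\,\p_\nu\zeta .
\]
The quotient $J/\det\nabla\Phi_1$ equals one near the plates. Hence $f=\det\nabla(\Psi_v\circ\Phi_1^{-1})-1$ is locally Lipschitz with $|f|+|\nabla f|=O(\eta^3)$. It has mean zero because $\det\Cay(B)=1$. Lemma \ref{lem:moser}, transferred to $Q_\eta$, gives $\Phi_2$ with $\det\nabla\Phi_2=1+f$ and $\nabla\Phi_2=I+O(\eta^3)$. Then
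\[
u=RU_1\,\Psi_v\circ\Phi_1^{-1}\circ\Phi_2^{-1}
\]
satisfies $\nabla u\in\Sigma$ and $u=Fx$ on $\p Q_\eta$.

Let $y=(\id-\frac12v)^{-1}\circ\Phi_1^{-1}\circ\Phi_2^{-1}$. In the matrix, $\nabla u(x)=RU_1\Cay(\nabla v(y(x)))+O(\eta^3)$. In a plate there is the additional factor $I-(J-1)\nu\otimes\nu$ on the right. As $\nu\perp e_3$, it changes $\sC_{13}$ only by $O(\eta^3)$. By Step 2 and \eqref{eq:matrixstate}, the state of $\nabla u$ is everywhere within $O(\eta)$ of $\mathcal C$.

\emph{Step 4: Piecewise affine approximation in the matrix.} Let $W\subset Q_\eta$ be a cube in the matrix. Then $y(W)$ lies in a cube $W'$ with centre $y_W=y(x_W)$ and side $(1+C\eta)\ell(W)$. Suppose that $W'$ also lies in the matrix, and put $a=\sup_{W'}|T_\eta|$ and $\omega=\ell(W)\sup_{W'}|\nabla T_\eta|$. Let $F_W\in\Sigma$ be the scalar multiple of $RU_1\Cay(\nabla v(y_W))$ with the right determinant. On $W$ we have $|\nabla y-I|\le C_0\eta a+O(\eta^2)$, and thus
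\[
\Big|F_W^{-1}\nabla u(x)-I-\eta X\big(T_\eta(y_W+x-x_W)-T_\eta(y_W)\big)\Big|\le C_0\eta^2a\omega+O(\eta^3).
\]
The term $\eta X(\dots)$ is of the form $\nabla\D\varphi$ with $|\nabla^3\varphi|\le C_0\eta\omega$. So Lemma \ref{lem:flat} applies to $F_W^{-1}u$. It produces gradients $F_W(I+X+Y)$ with $X\in\mathcal L$, $|X|\le C_0\eta\omega$ and $|Y|\le C_0\eta^2\omega(\omega+a)+O(\eta^3)$. Their states differ from $\pi_P(T_\eta(y_W))$ by at most $C_0\omega+O(\eta)$ in the first four components. Since $X_{23}+X_{32}=0$, they differ by at most $C_0\omega(\omega+a)+O(\eta)$ in the last one.

\emph{Step 5: The cost.} Fix a finite family $\W_0\subset\W$. For small $\eta$, Step 4 applies to each $W\in\W_0$. It gives a tiling of $W$ of content at most $C_0\ell(W)^{3-\gamma}$ with states within $o(1)$ of $\mathcal N_W$.

Let $\Omega_\eta$ be what remains of $Q_\eta$ after the closed cubes of $\W_0$ and the interfaces have been removed. Take the Whitney tiling for $\mu\dist(\cdot,\p\Omega_\eta)$. On its cubes in the matrix, Step 4 applies with $a\le C$ and $\omega\le C\mu$. Its cubes in the plate $\alpha$ have side at most $C\mu\eta d_\alpha$. On these, $\nabla u$ oscillates by at most $C\mu\eta^2+O(\eta^3)$, and we apply Lemma \ref{lem:flat} with $\psi=0$. In both cases the new states are within $C\mu+O(\eta)$ of $\mathcal C$. We fix $\mu$, independently of $\W_0$, so that they lie in a compact subset of $\mathcal F$.

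The distance to the union of $\p Q_\eta$ and the interfaces, raised to the power $-\gamma'$, has an integral which is bounded uniformly in $\eta$ (see Section \ref{sec:tilings}). On a cube $W\in\W\setminus\W_0$, the distance to the cubes of $\W_0$ is at least $\dist(\cdot,\p W)$. By H\"older's inequality, the content of the tiling of $\Omega_\eta$ is thus at most
\begin{equation}\label{eq:rest}
C\Big|Q\setminus\bigcup_{W\in\W_0}W\Big|^{1-\gamma/\gamma'}+C[\W\setminus\W_0]+o(1).
\end{equation}
On all cubes obtained so far we now insert the rescaled maps of Definition \ref{def:cost}, using (C1). Finally, we fill $Q$ with scaled translates of $Q_\eta$ by Whitney's construction, which multiplies the weighted sum by at most $C_0$. Hence $\Lambda(P)$ is bounded by the part of \eqref{eq:real} which belongs to $\W_0$, plus a multiple of \eqref{eq:rest}. Taking $\W_0=\emptyset$ and the Whitney tiling of $Q\setminus\Gamma$ gives $P\in\mathcal F$. Letting $\W_0$ exhaust $\W$ gives \eqref{eq:real}.
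\end{proof}

\section{Close to the wells: Construction of twin patterns}\label{sec:cost}

In this section we prove the following result.

\begin{prop}\label{prop:zero}
We have $\Lambda=0$ on $\Pi$.
\end{prop}

We first use one twin system at a time to show that the cost is finite and to reduce to $\tau=0$. We then treat $\tau=0$ by bundling.

\subsection{A single twin system}

\begin{lem}\label{lem:split}
Let $P=(\theta_2,z_2,\theta_3,z_3,\tau)$, $q\ge0$, $\varsigma=\pm1$, $\xi\in\R$ and $P^-=P-q(1,\varsigma,0,0,\xi)$. Assume that $P^-\in\mathcal F$ and that $(\theta',z',\theta_3,\xi,0)\in\mathcal F$ for some $\theta',z'$. Then $P\in\mathcal F$. If in addition $\Lambda(P^-)=0$, then $\Lambda(P)=0$.
\end{lem}

\begin{proof}
Choose $T_0=\sum q_j^\pm T_j^\pm+\xi T_*$ such that the first four components of $\pi(T_0)$ and $P$ agree, and let $\psi_*$ be the corresponding cubic. With $n=n_2^\varsigma$ in \eqref{eq:comb}, put
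\[
\psi=\psi_*+q\sum_\iota(\mu h_\iota)^3\zeta_\iota\,b(s_\iota).
\]
Near a plane $\{s_\iota=m\}=\{t=0\}$, the term with index $\iota$ is the sum of $\frac12q\mu h_\iota\zeta_\iota t_+^2$ and a smooth function. Cutting off the coefficient of $t_+^2$ at a distance of order $\mu h_\iota$ from the plane, we see from Section \ref{sec:tilings} that $\psi$ is a twin pattern for $P$.

Let $T^-=T_0-qT_2^\varsigma$. Off $\Gamma$ we have $|T-T^-|\le C\mu$ and $|\nabla T|\le C/\min\{h,d\}$, with $C$ independent of $h$ and $\mu$. Moreover $T=T^-$ where $d\ge Ch$. By \eqref{eq:piq} and Lemma \ref{lem:plate}, we have $\pi_P(T^-)=P^-$ and $\pi'(T^-)+S=(\theta',z',\theta_3,\xi,0)$ for a suitable $S$. So \eqref{eq:hyp} holds for a small $\mu$ which does not depend on $h$, and $P\in\mathcal F$.

Now let $\Lambda(P^-)=0$. We apply \eqref{eq:real} to the Whitney tiling for $c\min\{h,d,\dist(\cdot,\Gamma)\}$. If $c$ is small, all sets $\mathcal N_W$ lie in a compact subset of $\mathcal F$ which does not depend on $h$. The cubes in $\{d\ge Ch\}$ have $\mathcal N_W=\{P^-\}$ and contribute nothing. The other cubes have total content at most $C(\mu)h^{1-\gamma}$. Letting $h\to0$ gives $\Lambda(P)=0$.
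\end{proof}

\begin{cor}\label{cor:finite}
We have $\Pi\subset\mathcal F$. If $\Lambda$ vanishes on $\Pi\cap\{\tau=0\}$, then it vanishes on $\Pi$.
\end{cor}

\begin{proof}
Let $0<t\le1$. By (C2), $(t,0,t,0,0)\in\mathcal F$. Applying Lemma \ref{lem:split} with $\xi=0$, once for each sign, we obtain $(\theta,z,t,0,0)\in\mathcal F$ whenever $|z|\le\theta-t$. By (C3),
\begin{equation}\label{eq:half}
(t,0,\theta,z,0)\in\mathcal F\qquad\text{if }|z|\le\theta-t .
\end{equation}
Given $P\in\Pi$, choose $t$ so small that $|z_j|<\theta_j-t$ and that $\xi:=\tau/(\theta_2-t)$ satisfies $|\xi|\le\theta_3-t$. With $q^\pm=\frac12(\theta_2-t\pm z_2)>0$ we have
\[
P=(t,0,\theta_3,z_3,0)+q^+(1,1,0,0,\xi)+q^-(1,-1,0,0,\xi).
\]
By \eqref{eq:half}, both $(t,0,\theta_3,z_3,0)$ and $(t,0,\theta_3,\xi,0)$ lie in $\mathcal F$. Two applications of Lemma \ref{lem:split} give both claims.
\end{proof}

\subsection{Bundled twins}

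\begin{proof}[Proof of Proposition \ref{prop:zero}]
By Corollary \ref{cor:finite} we may assume that $\tau=0$. Number the twin systems by $i=1,\dots,4$, with variants $j_i$, normals $n_i$ and tensors $T_i$. By \eqref{eq:piq}, $P=\pi(T_0)$ with $T_0=\sum_iq_iT_i$ and $q_i>0$. Constants may depend on $P$. We construct $\psi$ on the large cube $Q_L=(0,L)^3$. The pattern on $Q$ is then $L^{-3}\psi(Lx)$, so the sum in \eqref{eq:real} acquires the factor $L^{\gamma-3}$. The parameters are chosen in the order $\mu$, $L$, $w_1,w_2,w_3,w_4$, where $\frac1{10}>w_1>\dots>w_4>0$.

\emph{Step 1: The residual strain.} Let $\delta_0=L^{-1/\beta}$. Choose a smooth function $\delta:Q_L\to[\delta_0,1]$ which equals $1$ near $\p Q_L$, equals $\delta_0$ at distance at least $C\mu^{-1}\log L$ from $\p Q_L$, and satisfies
\begin{equation}\label{eq:delta}
|\nabla^m\delta|\le C_m\mu\,\delta\qquad(m\ge1).
\end{equation}
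For instance, let $-\log\delta$ be a mollification at scale one of $\min\{\mu(\dist(\cdot,\R^3\setminus Q_L)-2)_+,\beta^{-1}\log L\}$.

\emph{Step 2: One-dimensional profiles.} For $i\le3$ let $\rho_i$ be a smooth $1$-periodic function of mean one which is supported in the $w_i$-neighbourhood of $\Z$ and satisfies $0\le\rho_i\le C/w_i$. Let $\rho_4$ be the sum of the unit masses at the integers. Let $f_i$ be periodic with mean zero and $f_i'''=\rho_i-1$. Then $f_i$, $f_i'$ and $f_i''$ are bounded by an absolute constant.

For $i\le3$ and $l\ge0$, divide $[-w_i,w_i]$ into $m_l=2^l\lceil(\mu\delta_0)^{-1}\rceil$ equal intervals. On each of them replace the measure $\rho_i\,dt$ by its two-point Gauss rule, which is a positive atomic measure with the same moments up to order three. Let $\rho_{i,l}$ be the resulting periodic measure. It has at most $2m_l$ atoms per period, and each interval carries mass at most $C/m_l$. As the moments agree, there is a periodic function $g_{i,l}$ with
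\begin{equation}\label{eq:g}
g_{i,l}'''=\rho_{i,l}-\rho_i,\qquad|g_{i,l}^{(3-a)}|\le Cm_l^{-a}\quad(a=1,2,3).
\end{equation}

\emph{Step 3: The pattern.} Plates of different systems must not cross. We therefore refine the bundle of system $i$ as it approaches a thinner bundle, and dissolve it just before they meet. Put
\[
d_j=\dist(x\cdot n_j,\Z),\qquad D_j=\{d_j\le3w_j\},\qquad r_i=\min_{j>i}(d_j+w_j)\quad(0\le i\le3).
\]
For $1\le i\le3$ choose finitely many smooth functions $\zeta_{i,l}\ge0$, $l\geq 0$, such that
\[
\supp\zeta_{i,l}\subset\{r_i\sim2^{-l}\}\cap\bigcap_{j>i}\{d_j\ge2w_j\},\qquad|\nabla^m\zeta_{i,l}|\le C_m2^{lm},
\]
and such that $\zeta_i=\sum_l\zeta_{i,l}$ is at most one and equals one outside $\bigcup_{j>i}D_j$. They are obtained by multiplying a dyadic partition of unity for $r_i$ with cut-off functions of $d_j/w_j$, $j>i$. Note that $r_i\le4w_j$ where such a cut-off function is not locally constant. We define
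\[
\psi=\psi_*+(1-\delta)\sum_{i=1}^4(-1)^{j_i}q_i\Big(f_i(x\cdot n_i)+\sum_l\zeta_{i,l}(x)g_{i,l}(x\cdot n_i)\Big),
\]
where $\nabla^3\psi_*=T_0$ and the inner sum is absent for $i=4$. The singular set of the $i$-th term lies in finitely many parallel planes and in $\{d_i\le w_i\}\cap\bigcap_{j>i}\{d_j\ge2w_j\}$. So the four singular sets are disjoint compact subsets of $Q_L$. Since all atoms are positive, $\psi$ is a twin pattern for $P$.

Off $\Gamma$ we have $g_{i,l}'''=-\rho_i$. The Leibniz rule, \eqref{eq:delta}, \eqref{eq:g} and $2^l/m_l\le\mu\delta$ give
\begin{equation}\label{eq:T}
\Big|T-\sum_i\tilde q_iT_i\Big|\le C\mu\delta,\qquad\tilde q_i=q_i\big(\delta+(1-\delta)(1-\zeta_i)\rho_i\big)\ \ (i\le3),\qquad\tilde q_4=q_4\delta .
\end{equation}
In the same way, with $\bar\zeta_i=(1-\delta)(1-\zeta_i)$,
\begin{equation}\label{eq:DT}
|\nabla T|\le\frac{C\mu\delta}{r_0}+C\sum_{i\le3}\big(\bar\zeta_i|\rho_i'|+|\nabla\bar\zeta_i|\rho_i\big).
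\end{equation}
The constants do not depend on $\mu$, $L$ or the $w_i$. By \eqref{eq:pi}, the last component of $\pi(T)$ is at most $C\mu\delta\max_i\tilde q_i$ in modulus. On the other hand, $\theta_2\theta_3\ge c\delta\max_i\tilde q_i$ for small $\mu$. The fourth component $\xi(T)$ of any $\pi'_\alpha(T)$ is at most $C\mu\delta$ in modulus. We can thus fix $\mu$ such that $\pi(T)$ and $\xi(T)$ satisfy
\begin{equation}\label{eq:inside}
\theta_j-|z_j|\ge c\delta,\qquad|\tau|\le\tfrac12\theta_2\theta_3,\qquad|\xi|\le\tfrac12\min\{\theta_2,\theta_3\}.
\end{equation}
As $T$ is bounded and $\Pi\subset\mathcal F$, hypothesis \eqref{eq:hyp} holds with $S=(\theta',0,0,0,0)$ and $\theta'$ large.

\emph{Step 4: A bound which is uniform in the widths.} Let $r=\min\{r_0,\dist(\cdot,\Gamma\cup\p Q_L)\}$. We claim that
\begin{equation}\label{eq:unif}
\int_{Q_L}r^{-\gamma'}\,dx\le C(L)\qquad\text{independently of }w_1,\dots,w_4 .
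\end{equation}
This is clear for the contributions of $r_0\ge\min_jd_j$, of $\p Q_L$ and of the fourth system. It remains to consider points $x$ with $\dist(x,\Gamma)\le cr_0(x)$ whose nearest point in $\Gamma$ lies in $\supp\zeta_{i,l}$ and on a plane which belongs to an atom of $\rho_{i,l}$. For these points $r_i(x)\le C2^{-l}$, so $d_j(x)\le C2^{-l}$ for some $j>i$. The normals $n_i$ and $n_j$ are linearly independent. By Fubini's theorem these points therefore contribute at most $C(L)2^{-l}m_l^{\gamma'}$. This is summable in $l$ because $\gamma'<1$.

\emph{Step 5: The cost.} Take the Whitney tiling for $r$. The class of a cube is the largest $j$ for which its closure meets $D_j$, or $0$ if there is no such $j$.

On a cube of class $0$ all $\zeta_i$ equal one. Thus $|T|+\ell(W)|\nabla T|\le C\delta$ by \eqref{eq:T} and \eqref{eq:DT}, and $\delta$ varies by a bounded factor. We subdivide these cubes by a fixed factor. By \eqref{eq:inside} we then have $\mathcal N_W\subset\delta(x_W)\circ\mathcal C$ with a compact set $\mathcal C\subset\Pi$ which depends only on $P$. Moreover $r\ge c\min\{d_1,\dots,d_4,\dist(\cdot,\p Q_L)\}$ on these cubes, so their content in each unit cube is bounded. By (C2) and Step 1, their contribution to \eqref{eq:real} is at most
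\[
CL^{\gamma-3}\big(L^3\delta_0^\beta+L^2\log L\big)\le CL^{\gamma-1}\log L .
\]

On a cube of class $j\ge1$ we have $\zeta_i=1$ for $i\ge j$. Hence $|T|+\ell(W)|\nabla T|$ is bounded in terms of $w_1,\dots,w_{j-1}$. We subdivide these cubes by a factor which depends only on $L,w_1,\dots,w_{j-1}$. By \eqref{eq:inside} the sets $\mathcal N_W$ then lie in a compact subset of $\Pi$ which depends only on the same parameters. Since $r\le d_j+w_j$, these cubes lie in $\{d_j\le Cw_j\}$. By \eqref{eq:unif} and H\"older's inequality we conclude that
\[
\Lambda(P)\le CL^{\gamma-1}\log L+\sum_{j=1}^4C(L,w_1,\dots,w_{j-1})\,w_j^{1-\gamma/\gamma'} .
\]
Choosing $L$ large and then $w_1,\dots,w_4$ successively small gives $\Lambda(P)=0$.
\end{proof}

\section{Exactly stress-free microstructures}\label{sec:exact}

By Proposition \ref{prop:zero} and (C1) there are $c,\eta_0>0$ such that the property in Definition \ref{def:cost} holds on all of $\mathcal K$ with $A=\frac12$. We fix such an $\eta_0$, which we may take small.

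\subsection{Reaching a neighbourhood of the wells}

Let $\mathcal G$ be the set of all $F\in\Sigma$ for which there are $c',C'>0$ such that every $F'\in\Sigma$ close to $F$ has the following property. There are a tiling of $Q$ of content at most $C'$ and a Lipschitz map with boundary values $F'x$ which is affine on each cube, with a gradient in $\Sigma$ that has a state in $\mathcal K$ at a level in $[c',\eta_0]$.

The set $\mathcal G$ is open in $\Sigma$. It contains $K_\vartheta$ for $\vartheta$ close to one, because these matrices have the state $P_*$ at a small positive level.

\begin{lem}\label{lem:lam}
The set $\mathcal G$ is lamination convex.
\end{lem}

\begin{proof}
Let $A,B\in\mathcal G$ be rank-one connected. It suffices to show that $F=A+\lambda(B-A)\in\mathcal G$ for $0<\lambda\le\lambda_0$ with an absolute constant $\lambda_0$, since iteration then covers the segment. Write $B-A=FN$ with $N=a\otimes n$ and $|n|=1$. As the determinant is constant on the segment, $a\cdot n=0$. With $h=1$ in \eqref{eq:comb}, put
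\[
\varphi=\sum_\iota(\mu h_\iota)^2\big(b(s_\iota)-b(s_\iota-\lambda\zeta_\iota)\big),\qquad v=(n\cdot\nabla\varphi)a-(a\cdot\nabla\varphi)n .
\]
By Section \ref{sec:tilings}, the sets $\{m<s_\iota<m+\lambda\zeta_\iota\}$ are pairwise disjoint if $\lambda_0$ is small. Let $O$ be their union. Since $b''(s)-b''(s-\vartheta)=1_{(0,\vartheta)+\Z}(s)-\vartheta$ for $0\le\vartheta<1$, we have
\[
\nabla v=(1_O-\lambda)N+O(\mu)\ \text{ in }Q,\qquad v=0\ \text{ on }\p Q .
\]
Moreover $\tr\nabla v=0$ and $\det\nabla v=0$. By Section \ref{sec:cayley}, the map $\Psi_v$ preserves volume and equals the identity on $\p Q$. In each Whitney cube of $Q$, the set $\p O$ lies in at most $C(\mu)$ Lipschitz graphs. So the complement of its image under $\id-\frac12v$ has a Whitney tiling of finite content. On each cube of this tiling, $\nabla\Psi_v$ is within $O(\mu)$ of $F^{-1}A$ or of $F^{-1}B$. By Lemma \ref{lem:flat} with $\psi=0$, we may make $\Psi_v$ affine on the cubes of a finer tiling of finite content, keeping these properties. If $\mu$ is small and $F'\in\Sigma$ is close to $F$, the gradients of $F'\Psi_v$ lie in the neighbourhoods of $A$ and $B$ from the definition of $\mathcal G$. Inserting the corresponding maps shows that $F\in\mathcal G$.
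\end{proof}

The next lemma goes back to Bhattacharya \cite{B92}. We recall the argument.

\begin{lem}\label{lem:diag}
The hull $K_\vartheta^{lc}$ contains every positive diagonal matrix whose logarithm lies in the triangle spanned by the logarithms of the matrices $\Delta^{(1-\vartheta)/3}U_j^\vartheta$. Consequently $\mathcal U\subset\mathcal G$.
\end{lem}

\begin{proof}
The hull is invariant under left multiplication by rotations and under conjugation with $\diag(1,-1,1)$. Let $D\ne D'$ be positive diagonal matrices in the hull with $D_{33}=D'_{33}$. They have the same determinant, so $|Dx|=|D'x|$ on some plane which contains $e_3$. Hence $D$ is rank-one connected to $RD'$ for a rotation $R$ about $e_3$. Up to such a rotation, each point of the connecting segment has the form $D''+te_1\otimes e_2$ with $D''$ positive and diagonal. Then $D''-te_1\otimes e_2$ lies in the hull as well, and so does $D''$. Along the segment, $D_{11}''$ takes all values between $D_{11}$ and $D_{11}'$. The same holds for the other coordinates. This gives first the edges of the triangle and then all segments parallel to an edge.

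In particular, $K_\vartheta^{lc}$ increases with $\vartheta$. For $\vartheta$ close to one it lies in $\mathcal G$ by Lemma \ref{lem:lam}.
\end{proof}

\subsection{The iteration}

\begin{prop}\label{prop:exact}
Let $\Omega$ be a bounded Lipschitz domain, $F\in\mathcal U$ and $0<s_0<1$. There are a Lipschitz solution $u$ of \eqref{eq:incl} and a constant $C$ such that, with $u=Fx$ outside $\Omega$,
\[
\int_{\R^3}|\nabla u(x+y)-\nabla u(x)|\,dx\le C|y|^{s_0}\qquad\text{for }|y|\le1 .
\]
Moreover, for every $0<h\le1$ there is $\chi:\Omega\to\{U_1,U_2,U_3\}$ with
\[
\int_\Omega\dist^2(\nabla u,SO(3)\chi)\,dx+h|D\chi|(\Omega)\le Ch^{s_0}.
\]
\end{prop}

\begin{proof}
Choose $\beta,\gamma$ with $\gamma-2\beta=s_0$. We use $F\in\mathcal G$ on each Whitney cube of $\Omega$. This gives a map $u_0$ and a tiling $\W_0$ of finite content, on whose cubes $\nabla u_0$ has states in $\mathcal K$ at levels $\eta_W\in[c',\eta_0]$. We obtain $(u_{m+1},\W_{m+1})$ from $(u_m,\W_m)$ by applying Definition \ref{def:cost} with $A=\frac12$ on each cube. Then
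\begin{equation}\label{eq:sum}
\sum_{m\ge0}\sum_{W\in\W_m}\eta_W^\beta\,\ell(W)^{3-\gamma}\le C .
\end{equation}
The gradients $\nabla u_m$ form a bounded martingale, so they converge almost everywhere to the gradient of a Lipschitz map $u$ with $u=Fx$ on $\p\Omega$. By \eqref{eq:sum} the levels tend to zero at almost every point. Hence $\nabla u\in K$. Let $F_W$ be the value of $\nabla u_m$ on $W\in\W_m$. It is the mean of $\nabla u$ over $W$, and the Euclidean norm is constant on $K$. Therefore
\begin{equation}\label{eq:var}
\int_W|\nabla u-F_W|^2\,dx=\big(|U_1|^2-|F_W|^2\big)|W|\le C\eta_W|W| .
\end{equation}

Given $h$, stop each nested sequence of cubes at the first one with $\ell(W)\le h$ or $\eta_W\le h^2$. The stopping cubes form a tiling $\W$ of $\Omega$. The level drops at most by the factor $c$ in each generation, so $\eta_W\gtrsim h^2$ on $\W$. By \eqref{eq:sum}, $[\W]\le Ch^{-2\beta}$, and hence
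\begin{equation}\label{eq:stop}
\sum_{W\in\W}\min\{\ell(W)^3,h\ell(W)^2\}\le h^\gamma[\W]\le Ch^{s_0}.
\end{equation}
On stopping cubes with $\ell(W)>h$ we have $\eta_W\le h^2$. By \eqref{eq:var}, the mean of $|\nabla u-F_W|$ over such a cube is at most $Ch$. For $|y|\le h$, the points $x\in\Omega\cup(\Omega-y)$ for which $x$ and $x+y$ do not lie in a common cube of this kind have measure at most $Ch^{s_0}$, by \eqref{eq:stop}. This proves the first estimate.

For the second estimate, let $\chi$ be the variant closest to $F_W$ on stopping cubes with $\ell(W)>h$, and let $\chi=U_1$ elsewhere. The claim then follows from \eqref{eq:var} and \eqref{eq:stop}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}

Let $sp<1$ and choose $s_0\in(sp,1)$. Since $\nabla u$ is bounded, Proposition \ref{prop:exact} gives $\|\nabla u(\cdot+y)-\nabla u\|_{L^p}^p\le C|y|^{s_0}$. Thus $\nabla u\in W^{s,p}(\Omega)$.

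Conversely, let $u$ be a solution with $\nabla u\in W^{s,p}(\Omega)$ and $sp\ge1$. The characteristic function of each variant is a Lipschitz function of $\nabla u$, so it lies in $W^{s,p}(\Omega)$. Integer-valued functions in this space are constant \cite[Appendix B]{BBM00}. By \eqref{eq:FJM}, $u$ is then affine and $F\in K$. This is impossible, because $|F|\le|\Delta^{(1-\vartheta)/3}U_1^\vartheta|<|U_1|$ on $K_\vartheta^{lc}$. \qed

\section{Nucleation: The volume-preserving case}\label{sec:pres}

We prove Theorem \ref{thm:1}, dropping the normalization $\lambda_2=1$. By Section \ref{sec:normal} we may take $\epsilon=1$ and $V\ge1$.

\subsection{Lower bounds}

It remains to show that $E_1(V)/V^{2/3}\to\infty$. We use the following closedness property. If $\chi_m\to\chi$ in $L^1_{loc}$, $u_m\rightharpoonup u$ in $H^1_{loc}$ and $\dist(\nabla u_m,SO(3)\chi_m)\to0$ in $L^2_{loc}$, then $\nabla u\in SO(3)\chi$ almost everywhere. To see this, apply \eqref{eq:FJM} with $U=\chi(x)$ on a ball around a Lebesgue point $x$ of $\chi$ and $\nabla u$, let $m\to\infty$, and then shrink the ball.

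Suppose that $E_1(V_m)\le CV_m^{2/3}$ with $V_m\to\infty$. After rescaling, we obtain nuclei of volume one with bounded surface energy and with elastic energy tending to zero. By the relative isoperimetric inequality, some unit cube contains a fixed portion of the nucleus. After translations and the subtraction of constants, a subsequence thus converges to a pair $(u,\chi)$ with $\nabla u\in SO(3)\chi$, $|D\chi|(\R^3)<\infty$ and $0<|\{\chi\ne I\}|\le1$.

Hence $\chi$ has a jump point with traces $I$ and $U_j$ for some $j$. A blow-up at this point yields a Lipschitz map whose gradient lies in $SO(3)$ on one half-space and in $SO(3)U_j$ on the other. By \eqref{eq:FJM} it is affine on both, so $|U_jx|=|x|$ on a plane. This plane contains a nonzero vector orthogonal to $e_j$. Thus $\lambda_2=1$, and $\Delta=1$ gives $\lambda_1=\lambda_2$, a contradiction.

\subsection{Upper bounds}

Since $\Delta=1$, Lemma \ref{lem:diag} gives $I\in\mathcal U$. We apply Proposition \ref{prop:exact} with $\Omega=Q$, $F=I$ and $h=V^{-1/3}$, rescale to a cube of volume $V$, and set $u=\id$ and $\chi=I$ outside. This yields
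\[
E_1(V)\le CV^{1-\frac{s_0}3}+CV^{\frac23}.
\]
As $s_0<1$ is arbitrary, Theorem \ref{thm:1} follows. \qed

\section{Nucleation: The case of a change of volume}\label{sec:change}

We prove Theorem \ref{thm:2}, again for $\epsilon=1$ and large $V$.

\subsection{Lower bounds}

We start with a nonlinear counterpart of \cite[Proposition 3.1]{KK11}.

\begin{lem}\label{lem:local}
Let $\Delta\ne1$. There is $c_0\in(0,1)$ such that, if
\[
\mu:=|M\cap B_1|\le c_0,\qquad|M\cap B_2|\le8\mu,\qquad\Per(M;B_2)\le c_0,
\]
then $\int_{B_2}\dist^2(\nabla u,SO(3)\chi)\,dx\ge c_0\mu^2$.
\end{lem}

\begin{proof}
Otherwise there is a sequence, whose index we suppress, with $\mu\to0$, $\Per(M;B_2)\to0$ and $\|e\|_{L^2(B_2)}=o(\mu)$, where $e=\dist(\nabla u,SO(3)\chi)$. Lipschitz truncation at a large fixed level changes $\nabla u$ in $L^2$ by at most $C\|e\|_{L^2}$ \cite[Proposition A.1]{FJM02}. So we may assume that $|\nabla u|\le C$.

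By \eqref{eq:FJM}, after a rigid motion, $v=u-\id$ has mean zero, has a symmetric mean gradient and satisfies $\|\nabla v\|^2_{L^2(B_2)}\le C\mu$. Linearizing the distance to $SO(3)$ gives
\begin{equation}\label{eq:sym}
|\sym\nabla v|\le C\big(e+1_M+|\nabla v|^2\big).
\end{equation}
By the Korn--Poincar\'e inequality, $v/\mu$ is bounded in $BD(B_2)$, which embeds compactly into $L^1$ \cite{T85}. So $v/\mu\to v_0$ in $L^1(B_2)$ along a subsequence. As $v/\sqrt\mu$ is bounded in $H^1$, it also follows that $\|v\|_{L^2(B_2)}=o(\sqrt\mu)$.

\emph{Step 1: The limit changes volume.} Let $\zeta\in C_c^\infty(B_{3/2})$ with $\zeta\ge1_{B_1}$. Then $\int\zeta(\det\nabla u-1)=(\Delta-1)\int_M\zeta+o(\mu)$. The function $\det\nabla u-1-\dv v$ is the divergence of a field which is bounded by $C|v||\nabla v|$, and this field is $o(\mu)$ in $L^1$. Hence
\begin{equation}\label{eq:div}
\Big|\int v_0\cdot\nabla\zeta\,dx\Big|\ge|\Delta-1|>0 .
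\end{equation}

\emph{Step 2: The strain concentrates near the nucleus.} By the Piola identity, $\dv\nabla v=\dv g$ with $g=\nabla u-\cof\nabla u$. Here $|g|\le C$, and $|g|\le Ce$ outside $M$. Let $v_1\in\dot H^1(\R^3;\R^3)$ solve $\dv\nabla v_1=\dv(g1_{M\cap B_2})$. Since $g1_{M\cap B_2}/\sqrt\mu\rightharpoonup0$ in $L^2$, we have $\|v_1\|_{L^2(B_2)}=o(\sqrt\mu)$. Caccioppoli's inequality then gives $\|\nabla(v-v_1)\|^2_{L^2(B_{3/2})}=o(\mu)$.

Let $m$ be the centred maximal function of $1_{M\cap B_2}$. By the theorem of Coifman and Rochberg, $m^{1/2}$ is an $A_1$ weight, so $m^{-1/2}$ is an $A_2$ weight with an absolute constant. Riesz transforms are bounded on $L^2$ with such weights; see \cite[Chapter 7]{G14} for both facts. As $m=1$ almost everywhere on $M\cap B_2$, we obtain $\int|\nabla v_1|^2m^{-1/2}\le C\mu$.

Put $t=(\mu+\Per(M;B_2))^{1/2}\to0$ and $O=\{m>t\}\cap B_{3/2}$. The two estimates show that $\int_{B_{3/2}\setminus O}|\nabla v|^2=o(\mu)$. Since $O$ contains almost all of $M\cap B_{3/2}$, \eqref{eq:sym} yields
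\begin{equation}\label{eq:off}
\int_{B_{3/2}\setminus O}|\sym\nabla v|\,dx=o(\mu).
\end{equation}

\emph{Step 3: Most lines avoid $O$.} Each $x\in O$ is the centre of a ball in which $M\cap B_2$ has volume fraction exactly $t$. Its radius satisfies $r\le C(\mu/t)^{1/3}<\frac12$, and the relative isoperimetric inequality gives $\Per(M;B_r(x))\ge ct^{2/3}r^2$. By Vitali's lemma, $O$ is covered by balls with $\sum r^2\le Ct^{-2/3}\Per(M;B_2)\to0$. Thus the lines parallel to $e_j$ which meet $O$ have measure $o(1)$. Integrating \eqref{eq:off} along the other lines shows that $\p_j(v_0\cdot e_j)=0$ in $B_{3/2}$ for $j=1,2,3$. Hence $\dv v_0=0$ there, which contradicts \eqref{eq:div}.
\end{proof}

We conclude with the covering argument of \cite{KK11}. For a density point $x$ of $M$, let $r=r(x)$ be the largest radius with $|M\cap B_r(x)|\ge\min\{r^3,r^{5/2}\}$. Then equality holds, and $|M\cap B_{ar}(x)|\le a^3|M\cap B_r(x)|$ for all $a\ge1$.

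The energy in $B_{2r}(x)$ is at least $cr^2$. For $r\le c_0^{-2}$ this follows from the relative isoperimetric inequality. For $r>c_0^{-2}$ we rescale and apply Lemma \ref{lem:local} with $\mu=r^{-1/2}$. Then either the perimeter is at least $c_0r^2$, or the elastic energy is at least $c_0r^3\mu^2=c_0r^2$.

By Vitali's lemma there are disjoint balls $B_{2r_i}(x_i)$ such that the balls $B_{10r_i}(x_i)$ cover almost all of $M$. Hence
\[
V\le C\sum_ir_i^{\frac52}\le C\Big(\sum_ir_i^2\Big)^{\frac54}\le CE_1(u,\chi)^{\frac54}.
\]

\subsection{Upper bounds}

Choose $\lambda$ strictly between $\lambda_2$ and $1$ and close to $\lambda_2$. By \eqref{eq:habit}, the matrix $\diag(\lambda,1,\Delta/\lambda)$ has the middle eigenvalue $1$, and by Lemma \ref{lem:diag} it lies in $\mathcal U$. It preserves lengths on a plane. After a rotation we thus obtain $F=I+a\otimes n\in\mathcal U$ with $|n|=1$.

We use a lens as in \cite{KK11}. Write $x=x'+tn$ with $x'\perp n$, and set
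\[
g(x')=L\big(1-L^{-2}|x'|\big)_+,\qquad M=\{|t|<g(x')\},
\]
where $L\sim V^{1/5}$ is chosen such that $|M|=V$. Let $u=Fx$ in $M$ and
\[
u(x)=x+\operatorname{sgn}(t)\,g(x')\Big(1-\frac{|t|-g(x')}{L^2}\Big)_+a\qquad\text{outside }M .
\]
Outside $M$, the field $\nabla u-I$ is bounded by $C/L$ and is supported in a set of volume $CL^6$. So the elastic energy of the austenite is at most $CL^4$. The same bound holds for the area of $\p M$.

On each Whitney cube $W$ of $M$ with $\ell(W)\ge1$ we insert the construction of Proposition \ref{prop:exact} with $h=1/\ell(W)$. Including the faces of $W$, this costs at most $C\ell(W)^{3-s_0}$. The rest of $M$ has volume at most $CL^4$, and there we set $\chi=U_1$. In total,
\[
E_1(V)\le CL^4+C\int_M\dist(x,\p M)^{-s_0}\,dx\le CL^{5-s_0}\le CV^{1-\frac{s_0}5}.
\]
As $s_0<1$ is arbitrary, Theorem \ref{thm:2} follows. \qed

\appendix

\section{Volume-preserving corrections}\label{app}

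We arrange the Whitney cubes of $Q$ in a tree whose root is a central cube. Each other cube shares a part of a face with its parent, and a larger cube or the root is reached after boundedly many steps. We write $W'\preceq W$ if $W'$ is $W$ or one of its descendants. These cubes lie within distance $C\ell(W)$ of $W$, so
\begin{equation}\label{eq:tree}
\sum_{W'\preceq W}|W'|\le C|W| .
\end{equation}

\subsection{Proof of Lemma \ref{lem:moser}}

Let $\|f\|_*$ be the supremum over all Whitney cubes $W$ of the $C^{1/2}$ norm of $f$ on a fixed small dilate of $W$, rescaled to unit size. Let $(\zeta_W)$ be a Whitney partition of unity and let $b_W\in C_c^\infty(W)$ be rescaled copies of a bump function, with integral one. For $f$ of mean zero put
\[
m_W=\sum_{W'\preceq W}\int\zeta_{W'}f,\qquad f_W=\zeta_Wf-m_Wb_W+\sum_{W'\text{ child of }W}m_{W'}b_{W'} .
\]
Then $\int f_W=0$ and $\sum_Wf_W=f$, and $\|f_W\|_*\le C\|f\|_*$ by \eqref{eq:tree}. Each $f_W$ is compactly supported in a convex set which contains $W$, has diameter at most $C\ell(W)$ and lies in $\{d\ge c\ell(W)\}$. Bogovskii's operator on this set inverts the divergence, preserves compact supports and maps $C^{1/2}$ to $C^{1,1/2}$ \cite{CM10}. Summing over $W$ gives a linear operator $\mathcal B$ with
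\[
\dv\mathcal Bf=f,\qquad\mathcal Bf=0\ \text{ on }\p Q,\qquad\|\nabla\mathcal Bf\|_*\le C\|f\|_* .
\]
If $w=0$ on $\p Q$, then $\det(I+\nabla w)-1-\dv w$ has mean zero and is at least quadratic in $\nabla w$. Hence
\[
w\mapsto\mathcal B\big(f-\det(I+\nabla w)+1+\dv w\big)
\]
is a contraction of $\{w=0\text{ on }\p Q,\ \|\nabla w\|_*\le Ca\}$ for small $a$. Its fixed point gives $\Phi=\id+w$. \qed

\subsection{Proof of Lemma \ref{lem:flat}}

By scaling we may assume that the cube is $Q$.

\emph{Step 1: Graded splines.} Let $m\in\{1,3\}$ and $|\nabla^m\psi|\le1$ on $Q$. We claim that there is $\tilde\psi$ with
\[
|\nabla^i(\tilde\psi-\psi)|\le Cd^{m-i}\qquad(0\le i\le m)
\]
which is piecewise polynomial of degree at most $m$. Here each Whitney cube is divided into convex pieces by a scaled copy of one fixed finite partition.

Let $B$ be the box spline with the $m+3$ directions $\xi_j=(1,j,j^2)$, $0\le j\le m+2$. Any three of them are linearly independent, also modulo $7$. We use the following facts from \cite{BHR93}. The function $B$ has compact support, lies in $W^{m,\infty}$, and is piecewise polynomial of degree $m$ off the planes $\{x\cdot(\xi_i\times\xi_j)\in\Z\}$. The map $q\mapsto\sum_{z\in\Z^3}q(z)B(\cdot-z)$ is a bijection of the polynomials of degree at most $m$. Finally, $B=\sum_za_zB(7\,\cdot-z)$, where
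\[
\sum_za_z\omega^z=7^{-m}\prod_j\big(1+\omega^{\xi_j}+\dots+\omega^{6\xi_j}\big).
\]
By the independence modulo $7$, this symbol vanishes to order at least $m+1$ at every nontrivial triple $\omega$ of seventh roots of unity. So refinement maps polynomial coefficient sequences of degree at most $m$ to sequences of the same kind.

Extend $\psi$ to $\R^3$ with $|\nabla^m\psi|\le C$. Choose a finite combination $\lambda$ of point evaluations such that $S_0\psi=\sum_z\lambda(\psi(\cdot+z))B(\cdot-z)$ reproduces polynomials of degree at most $m$. Let $S_l$ be the same operator at scale $7^{-l}$. Then $|\nabla^i(S_l\psi-\psi)|\le C7^{-l(m-i)}$, and refinement gives
\[
S_{l+1}\psi-S_l\psi=\sum_zc_{l,z}B(7^{l+1}\cdot-z)
\]
with coefficients which depend linearly and locally on $\psi$. For a polynomial $\psi$ of degree at most $m$ they form a polynomial sequence which represents zero, so they vanish. By Taylor's theorem, $|c_{l,z}|\le C7^{-lm}$ in general.

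Let $\tilde\psi$ be the sum of $S_0\psi$ and of all terms $c_{l,z}B(7^{l+1}\cdot-z)$ whose support comes within $7^{-l}$ of $\p Q$. On a Whitney cube of side $7^{-l}$, all terms of levels below $l-C$ are present and all terms of levels above $l+C$ are absent. Thus $\tilde\psi$ differs there from $S_l\psi$ by boundedly many terms of comparable scale. This proves the claim.

\emph{Step 2: Moving mass by piecewise affine maps.} The idea of this step goes back to Henriques and Pak \cite{HP04}. Fix a polyhedron with connected interior and a finite partition of it into convex polytopes. Let two piecewise constant densities have the same integral and be within a small distance $t$ of $1$. We claim that one is pushed forward to the other by a homeomorphism which is the identity on the boundary, is affine on boundedly many convex pieces, and has gradient $I+O(t)$.

The basic move displaces an interior point $o$ of a convex polytope, fixes the boundary, and is affine on the cone from $o$ over each face. In a simplex, such a move equalizes any density which is constant on the four cones. In a bipyramid whose axis meets the middle triangle in an interior point $o$, a move along the axis equalizes any density which is constant on the two halves.

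Now refine the partition to a triangulation. Using a spanning tree, it suffices to transfer a small mass between two simplices with a common face. Choose a small bipyramid over this face with one apex inside each simplex. An equalizing move in the bipyramid, followed by the inverse of another one, transfers the mass between its halves. Then equalize in each simplex, with the apex as the point $o$. This proves the claim.

\emph{Step 3: Conclusion.} Apply Step 1 to $\psi$ with $m=3$ and to the components of $w$ with $m=1$. The map $\Psi_0=\id+\D\tilde\psi+\tilde w$ is piecewise affine and equals $\Psi$ on $\p Q$. Hence $f=\det\nabla\Psi_0-1$ has mean zero. Since $\dv\D\tilde\psi=0$, we have $|f|\le t:=C(a^2+a')$.

By Step 2 we first equalize the density $1+f$ in each Whitney cube. We then transfer the mass $\sum_{W'\preceq W}\int_{W'}f$ from each cube $W$ to its parent. By \eqref{eq:tree} this mass is $O(t|W|)$. Only finitely many configurations of a cube and its parent occur up to scaling, and the transfers can be grouped into boundedly many rounds with disjoint supports.

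The composition $\Phi$ of these maps equals the identity on $\p Q$ and satisfies $\det\nabla\Phi=1+f$ and $|\nabla\Phi-I|\le Ct$. Each Whitney cube $W$ splits into boundedly many convex pieces on which $\Phi$ and $\Psi_0$ are affine. The map $\tilde\Psi=\Psi_0\circ\Phi^{-1}$ has the required gradients and is affine on the images of these pieces. Each image has a Whitney tiling of content at most $C\ell(W)^{3-\gamma}$, and the sum over $W$ is finite. \qed

\begin{thebibliography}{AKKR22}

\bibitem[AKKR22]{AKKR22} I.~Akramov, H.~Kn\"upfer, M.~Kru\v z\'ik, A.~R\"uland, \emph{Minimal energy for geometrically nonlinear elastic inclusions in two dimensions}, arXiv:2207.13746.

\bibitem[BJ87]{BJ87} J.~M.~Ball, R.~D.~James, \emph{Fine phase mixtures as minimizers of energy}, Arch. Ration. Mech. Anal. 100 (1987).

\bibitem[BG15]{BG15} P.~Bella, M.~Goldman, \emph{Nucleation barriers at corners for a cubic-to-tetragonal phase transformation}, Proc. Roy. Soc. Edinburgh Sect. A 145 (2015).

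\bibitem[B92]{B92} K.~Bhattacharya, \emph{Self-accommodation in martensite}, Arch. Ration. Mech. Anal. 120 (1992).

\bibitem[BHR93]{BHR93} C.~de Boor, K.~H\"ollig, S.~Riemenschneider, \emph{Box Splines}, Springer, 1993.

\bibitem[BBM00]{BBM00} J.~Bourgain, H.~Brezis, P.~Mironescu, \emph{Lifting in Sobolev spaces}, J. Anal. Math. 80 (2000).

\bibitem[CDK07]{CDK07} S.~Conti, G.~Dolzmann, B.~Kirchheim, \emph{Existence of Lipschitz minimizers for the three-well problem in solid-solid phase transitions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 24 (2007).

\bibitem[CM10]{CM10} M.~Costabel, A.~McIntosh, \emph{On Bogovski\u{\i} and regularized Poincar\'e integral operators for de Rham complexes on Lipschitz domains}, Math. Z. 265 (2010).

\bibitem[DM90]{DM90} B.~Dacorogna, J.~Moser, \emph{On a partial differential equation involving the Jacobian determinant}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).

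\bibitem[DPR20]{DPR20} F.~Della Porta, A.~R\"uland, \emph{Convex integration solutions for the geometrically nonlinear two-well problem with higher Sobolev regularity}, Math. Models Methods Appl. Sci. 30 (2020); arXiv:1905.12521.

\bibitem[DK03]{DK03} G.~Dolzmann, B.~Kirchheim, \emph{Liquid-like behavior of shape memory alloys}, C. R. Math. Acad. Sci. Paris 336 (2003).

\bibitem[FJM02]{FJM02} G.~Friesecke, R.~D.~James, S.~M\"uller, \emph{A theorem on geometric rigidity and the derivation of nonlinear plate theory from three-dimensional elasticity}, Comm. Pure Appl. Math. 55 (2002).

\bibitem[G14]{G14} L.~Grafakos, \emph{Classical Fourier Analysis}, third edition, Springer, 2014.

\bibitem[HP04]{HP04} A.~Henriques, I.~Pak, \emph{Volume-preserving PL-maps between polyhedra}, preprint, 2004.

\bibitem[K98]{K98} B.~Kirchheim, \emph{Lipschitz minimizers of the 3-well problem having gradients of bounded variation}, preprint, MPI MIS Leipzig, 1998.

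\bibitem[KK11]{KK11} H.~Kn\"upfer, R.~V.~Kohn, \emph{Minimal energy for elastic inclusions}, Proc. R. Soc. A 467 (2011).

\bibitem[KKO13]{KKO13} H.~Kn\"upfer, R.~V.~Kohn, F.~Otto, \emph{Nucleation barriers for the cubic-to-tetragonal phase transformation}, Comm. Pure Appl. Math. 66 (2013).

\bibitem[KO19]{KO19} H.~Kn\"upfer, F.~Otto, \emph{Nucleation barriers for the cubic-to-tetragonal phase transformation in the absence of self-accommodation}, ZAMM 99 (2019).

\bibitem[KM94]{KM94} R.~V.~Kohn, S.~M\"uller, \emph{Surface energy and microstructure in coherent phase transitions}, Comm. Pure Appl. Math. 47 (1994).

\bibitem[MR25]{MR25} L.~Machill, A.~R\"uland, \emph{The energy scaling behaviour of singular perturbation models of staircase type in linearized elasticity for higher order laminates}, arXiv:2511.11102.

\bibitem[M\v S99]{MS99} S.~M\"uller, V.~\v Sver\'ak, \emph{Convex integration with constraints and applications to phase transitions and partial differential equations}, J. Eur. Math. Soc. 1 (1999).

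\bibitem[RTZ19]{RTZ19} A.~R\"uland, J.~M.~Taylor, C.~Zillinger, \emph{Convex integration arising in the modelling of shape-memory alloys: some remarks on rigidity, flexibility and some numerical implementations}, J. Nonlinear Sci. 29 (2019).

\bibitem[RT23]{RT23} A.~R\"uland, A.~Tribuzio, \emph{On scaling laws for multi-well nucleation problems without gauge invariances}, J. Nonlinear Sci. 33 (2023); arXiv:2206.05164.

\bibitem[RT24]{RT24} A.~R\"uland, A.~Tribuzio, \emph{On the scaling of the cubic-to-tetragonal phase transformation with displacement boundary conditions}, J. Elasticity 156 (2024).

\bibitem[RZZ18]{RZZ18} A.~R\"uland, C.~Zillinger, B.~Zwicknagl, \emph{Higher Sobolev regularity of convex integration solutions in elasticity: the Dirichlet problem with affine data in $\mathrm{int}(K^{lc})$}, SIAM J. Math. Anal. 50 (2018).

\bibitem[T85]{T85} R.~Temam, \emph{Mathematical Problems in Plasticity}, Gauthier-Villars, 1985.

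\bibitem[TZ24]{TZ24} A.~Tribuzio, K.~Zemas, \emph{Energy barriers for boundary nucleation in a two-well model without gauge invariance}, arXiv:2403.04567.

\end{thebibliography}

\end{document}
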